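\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{tm}{Theorem}
\newtheorem{defi}[tm]{Definition}
\newtheorem{rem}[tm]{Remark}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{prop}[tm]{Proposition}

\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\tX}{\widetilde X}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}
\title[Zeros of pseudo-Abelian integrals]{An explicit bound for the number of zeros of pseudo-Abelian integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound explicitly the number of zeros of a pseudo-Abelian integral on a whole period annulus of a Darboux first integral $P_1^{a_1}\cdots P_k^{a_k}$. The bound does not depend on the coefficients of the polynomials $P_l$ or of the integrand. For Diophantine exponents, and hence for almost all exponents, it equals $m\exp(n^C)$, where $n$ bounds the degrees of the $P_l$, $m$ is the degree of the integrand, and $C$ depends only on the exponents.
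\end{abstract}

\subjclass[2020]{Primary 34C08, Secondary 34C07, 34M10}
\keywords{Infinitesimal Hilbert problem, Darboux integrable systems, pseudo-Abelian integrals, global non-oscillation}
\maketitle

\section{Introduction}

We start with the functions whose zeros are to be counted, cf. \cite{No}. Throughout, $k,n\ge2$ and $m\ge1$.

\begin{defi}{\rm Take $P_1,\dots,P_k\in\bR[x,y]$ of degree at most $n$ and a unit vector $a\in\bR^k$ of {\it exponents}. The level curves of
$$\phi=a_1\log|P_1|+\dots+a_k\log|P_k|$$
are trajectories of a polynomial vector field, called {\it Darboux integrable}. A {\it period annulus} is a continuous family of ovals $O_\tau\subset\{\phi=\tau\}$, with $\tau$ in an open interval, which avoid the zeros of the $P_l$ and the critical points of $\phi$. A {\it pseudo-Abelian integral of degree} $m$ is a function
\begin{equation}\label{eq:I}
I(\tau)=\oint_{O_\tau}\eta,\qquad \eta=\frac{\omega}{(P_1\cdots P_k)^j},
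\end{equation}
where $\omega$ is a polynomial $1$-form of degree at most $m$ and $0\le j\le m$.}
\end{defi}

If $I\not\equiv0$, its zeros bound the number of limit cycles of $d\phi+\varepsilon\eta=0$ born from the ovals $O_\tau$. Estimating their number is the infinitesimal Hilbert problem for Darboux systems \cite{Ar}, \cite{No}.

\medskip
The Hamiltonian case is now well understood. There $I$ is an Abelian integral and solves a Fuchsian equation. Novikov and Shapiro \cite{NS}, motivated by Hilbert's 16th problem, studied when the solutions of such equations have finitely many zeros on the slit sphere, and asked for quantitative estimates. For Abelian integrals, Varchenko \cite{Va} and Khovanskii \cite{Kh} proved that a uniform bound exists. Binyamini, Novikov and Yakovenko \cite{BNY} found a double exponential bound, see also \cite{BD}, and Dong, Liu and Sun \cite{DLS} recently obtained a polynomial one.

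Much less is known for Darboux systems. For rational exponents the order of the Fuchsian equation, and with it each of these bounds, grows with the denominators. For irrational exponents there is in general no such equation. Novikov \cite{No} and Bobie\'nski and Marde\v si\'c \cite{BM} proved that the number of zeros is locally bounded near a generic system. Several degenerations were treated later \cite{BMN1}, \cite{BMN2}, \cite{Br}. These results are existential, and the computation of a bound is raised in \cite{No} as a separate question. The finiteness of the Hilbert numbers announced in \cite{OA} would bound the number of sign changes of $I$, but its statement gives no value for the bound. To our knowledge, no explicit estimate on a whole period annulus has been available for general polynomials $P_l$, even for one irrational vector of exponents.

\medskip
Our main result is such an estimate. The polynomials are arbitrary: the curves $\{P_l=0\}$ may be singular or tangent, and critical points and values may collide.

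\begin{tm}\label{th:main}
Suppose that for some $0<\kappa\le1$ and $\beta\ge1$,
$$|\langle\la,a\rangle|\ge\kappa|\la|^{-\beta}\quad\text{for all }\la\in\bZ^k\setminus\{0\}.$$
Then the integral \eqref{eq:I} has at most
$$m\exp\big((n/\kappa)^C\big)$$
isolated zeros, counted with multiplicities. The constant $C$ is computable from $k$ and $\beta$.
\end{tm}

Almost every $a$ satisfies this assumption with $\beta=k$ and some $\kappa$. Theorem~\ref{th:main} is a special case of a bound valid for all rationally independent exponents. Put
$$\psi(M)=\max\big(M,\ \max\{|\langle\la,a\rangle|^{-1}:\ \la\in\bZ^k,\ 0<|\la|\le M\}\big).$$

\begin{tm}\label{th:gen}
There is a computable $C=C(k)$ such that, with $A=\psi(\psi(n^C)^C)$, the integral \eqref{eq:I} has at most $m\exp\big((\log\psi(e^A))^C\big)$ isolated zeros, counted with multiplicities.
\end{tm}

Only finitely many $\la$ enter this bound. It therefore applies also to rational exponents without short relations, and does not depend on their denominators. For positive exponents, which is the setting of \cite{No}, no arithmetic assumption is needed.

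\begin{cor}\label{cor:pos}
For any fixed positive exponents, the number of isolated zeros of \eqref{eq:I} is at most $m$ times an explicit function of $n$. If the exponents are positive and algebraic, it is at most $m\exp(n^{C})$ with $C=C(a)$.
\end{cor}

Our bound deteriorates when $a$ approaches a rational hyperplane, and we do not expect exponential growth in $n$ to be the truth. So we leave the following open.

\medskip\noindent
{\bf Problem.} Find an explicit bound which does not depend on the exponents. Can it be polynomial in $n$?

\begin{rem}{\rm The proof uses no differential equation. If $I$ has many zeros in a disk, it is much larger on a bigger disk. We follow this growth along analytic continuations, and get a sequence of cycles with rapidly increasing integrals. In a lattice of finite rank this must stop, since an integer relation bounds the last integral by the earlier ones. The homology of a Darboux leaf has infinite rank. The key step, Lemma~\ref{lm:jump}, shows that the growth can always be passed to a jump of the function across a cut, and up to translations these jumps lie in finitely many lattices of small rank.

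Several ingredients are borrowed. Growth estimates were combined with monodromy in \cite{IY} and \cite{GI}. Clusters of singular points are separated by annuli as in \cite{BNY}. Difference equations for pseudo-Abelian integrals near a polycycle appear in \cite{No} and \cite{BM}. Lemma~\ref{lm:hodge} is a variant of Borel's proof of the monodromy theorem, which is applied to wide annuli in \cite{DLS}; for the subharmonicity of the Hodge norm, cf. \cite{Fo}. Lemma~\ref{lm:strip} is an infinite order counterpart of the estimate of \cite{NS} for exponential polynomials in a strip, and uses Leont'ev's interpolating function \cite{Le}.}
\end{rem}

\section{Proofs}

The argument is divided into seven steps.

\medskip\noindent
Step 1. Reductions and notation.

Theorem~\ref{th:main} follows from Theorem~\ref{th:gen}, since its assumption gives $\psi(M)\le M^\beta/\kappa$. To get Corollary~\ref{cor:pos}, let $E$ be the $\bQ$-span of the $a_l$. The $\bQ$-linear maps $E\to\bR$ positive on all $a_l$ form a nonempty open cone. It contains a basis of $E^*$ taking integer values on the $a_l$. In the dual basis, $a_l=\sum_j e_{lj}b_j$ with positive integers $e_{lj}$. Thus $\phi=\sum_jb_j\log|\prod_lP_l^{e_{lj}}|$ has independent exponents. (If $\dim E=1$, add the polynomial $1$ with exponent $\sqrt2\,b_1$.) Theorem~\ref{th:gen} applies with $O(n)$ and $O(nm)$ in place of $n$ and $m$. For algebraic exponents, Liouville's inequality allows us to use Theorem~\ref{th:main}.

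\medskip
We turn to Theorem~\ref{th:gen}. The letter $C$ denotes computable constants depending only on $k$, which may change from line to line. Fix $C_0=C_0(k)$ sufficiently large; the constants $C$ will not depend on it. Put
$$A_0=\psi(n^{C_0}),\qquad A=\psi(A_0^{C_0}),\qquad B=\log\psi(e^A).$$
We may assume that $B$ is finite. Note that $n^{C_0}\le A_0$ and $A_0^{C_0}\le A\le B$. A quantity is {\it moderate} if it is at most $B^C$. The letter $\Theta$ denotes numbers of the form $\exp(B^C)$, so a moderate power of $\Theta$ is again a $\Theta$. We must show that $I\not\equiv0$ has at most $\Theta m$ zeros inside any compact interval $J_0$ of its domain.

We may assume that all $P_l$ are positive on the ovals. A small perturbation of $P_l$ and $a$ changes $I$ arbitrarily little in a complex neighborhood of $J_0$. Until the end of Step 7 we work with a perturbation such that $a$ is rational, $|a|\le1$, the polynomials $P_1,P_2$ have coprime leading forms of degree $n$, and
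\begin{equation}\label{eq:dio}
|\langle\la,a\rangle|\ge\frac1{2A_0},\ \ \frac1{2A},\ \ \frac{e^{-B}}2\qquad\text{for}\quad 0<|\la|\le n^{C_0},\ \ A_0^{C_0},\ \ e^A,
\end{equation}
respectively. No estimate will depend on the denominator of $a$.

Let $X=\{P_1\cdots P_k\ne0\}\subset\bC^2$ and
$$\tX=\{(x,y,z)\in X\times\bC^k:\ e^{z_l}=P_l(x,y),\ l=1,\dots,k\}.$$
The map $z:\tX\to\bC^k$ is proper, and $|(x,y)|\le\mathrm{const}\cdot e^{|\Re z|}$. The group $\bZ^k$ acts on $\tX$ by $z\mapsto z+2\pi i\la$. From now on $\phi=\langle a,z\rangle$ is a holomorphic function on $\tX$, and $L_\tau=\phi^{-1}(\tau)$. The pairing $\langle\cdot,\cdot\rangle$ is complex bilinear. For $Q\subset\tX$ put
$$Q^R=\{p\in\tX:\ |\Im z(p)-\Im z(p')|\le R\text{ for some }p'\in Q\}.$$

\medskip\noindent
Step 2. Transport of cycles.

\begin{lm}\label{lm:crit}
Let $\delta=1/(4A_0^2)$, $\xi\in\bC^k$ and $|\Re\xi-a|\le\delta$. Then $\langle\xi,z\rangle$ has at most $(kn)^2$ orbits of critical points. For each critical point $p$ of it there is a critical point $p'$ of $\phi$ with
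$$|z(p)-z(p')|\le\Lambda,\quad|\phi(p)-\phi(p')|\le\Lambda|\xi-a|,\qquad\Lambda=A_0\log\frac{2+|\xi|}\delta .$$
\end{lm}

\begin{proof}
Put $\xi_t=a+t(\xi-a)$. By \eqref{eq:dio},
\begin{equation}\label{eq:xi}
|\langle\la,\xi_t\rangle|\ge\delta\qquad\text{for }0\le t\le1,\quad0<|\la|\le n^{C_0}.
\end{equation}
For these $t$ the form $\langle\xi_t,dz\rangle$ has finitely many zeros in $X$. Otherwise it would vanish on a curve of degree at most $n^C$. At a puncture of that curve the orders of the $P_l$ form a vector $\la$, nonzero by properness, and the residue $\langle\la,\xi_t\rangle$ would be zero. Now B\'ezout's theorem gives the first claim.

It follows that the two equations $\langle\xi_t,dz\rangle=0$ in $X\times\bC$ define an irreducible curve $\Gamma$ through $(p,1)$, of degree at most $n^C$, on which $t$ is not constant. Lift the segment from $t=1$ to $t=0$ to the compact normalization of $\Gamma$.

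Fix $l$ with $P_l$ not constant on $\Gamma$. Let $E_l$ be the set of finite values of $\log|P_l|$ at the ramification points of $P_l$ and at the zeros and poles of all $P_j$. It has at most $n^C$ elements. Over an interval of $\bR\setminus E_l$, each component of $\Gamma$ is a vertical strip modulo $2\pi i$, with a coordinate $\zeta$ such that
$$z=\la\zeta+g(\zeta),\qquad\la\in\bZ^k,\quad\la_l\ge1,\quad g_l=0,\quad g(\zeta+2\pi i)=g(\zeta).$$
By B\'ezout's theorem, each $\arg P_j$ varies by at most $n^C$ along horizontal lines and along vertical periods. So $|\la|$ and the oscillation of $\Im g$ are at most $n^C$. The Fourier expansion of $g$ then gives $|g'|\le n^Ce^{-\Delta/n^C}$ wherever $\Delta=\dist(\Re z_l,E_l)\ge n^C$.

On our lift $\langle\xi_t,\la+g'\rangle=0$, so \eqref{eq:xi} forces $\Delta\le n^C\log((2+|\xi|)/\delta)$. Hence $\Re z_l$ stays in an interval of length at most $n^C\log((2+|\xi|)/\delta)$. By properness the lift does not leave $X\times\bC$, and it ends at a critical point $p'$ of $\phi$. Along it $\Im z$ varies by at most $n^C$, again by B\'ezout's theorem. Thus $|z-z(p)|\le\Lambda$ on the whole lift. The last estimate follows by integrating $d\phi=-t\langle\xi-a,dz\rangle$ by parts.
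\end{proof}

Let $\chi\le(kn)^2$ be the number of orbits of critical points of $\phi$. (If there are none, we declare one orbit critical.) Since $a$ is rational, the critical values form a discrete set. Their real parts form a set $\Sigma$ of at most $\chi$ numbers. A {\it gap} is a component of $\{\tau:\Re\tau\notin\Sigma\}$. Put $R_0=A_0^4$ and $\Delta(p)=\dist(\Re\phi(p),\Sigma)$. Let $\rho(p)$ be the minimum of $1$ and of the numbers $|\phi(p)-\phi(p')|$, where $p'$ is critical and $|z(p)-z(p')|<R_0$.

\begin{lm}\label{lm:field}
Off the critical points there is a smooth $\bZ^k$-invariant vector field $V$ with $d\phi(V)=1$ such that $|dz(V)|\le R_0/\rho$ everywhere, and $|\Im\, dz(V)|\le R_0e^{-\Delta/R_0}$ where $\Delta\ge R_0$.
\end{lm}

\begin{proof}
The conditions are convex and $1/\rho$ is lower semicontinuous. By a partition of unity, it suffices to satisfy them strictly at one point $p$. Let $T\subset\bC^k$ be the image of $dz$ at $p$, and let $T^\perp$ be its annihilator. The least norm of $v\in T$ with $\langle a,v\rangle=1$ is $1/\dist(a,T^\perp)$. If this distance is at most $\delta$, Lemma~\ref{lm:crit} gives $\rho(p)\le A_0^2\dist(a,T^\perp)$. In both cases we can take $|v|\le4A_0^2/\rho(p)$.

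Now let $\Delta(p)\ge R_0$. Put $\Xi=e^{\Delta/A_0^2}$ and $\|v\|=\delta|\Re v|+\Xi|\Im v|$. Suppose that $\Re\langle a,v\rangle\le\|v\|$ on $T$. The Hahn--Banach theorem then yields $\xi\in T^\perp$ with $|\Re\xi-a|\le\delta$ and $|\Im\xi|\le\Xi$. Lemma~\ref{lm:crit} gives $\Delta\le A_0\log((4+\Xi)/\delta)<\Delta$, which is absurd. So some $v\in T$ has $\Re\langle a,v\rangle=1$ and $\|v\|<1$. The vector $v'=v/\langle a,v\rangle$ satisfies $|v'|\le1/\delta$ and $|\Im v'|\le2/(\delta\Xi)$, as required.
\end{proof}

A {\it path} will consist of finitely many segments and circular arcs, its {\it links}, and will avoid the critical values. Its {\it cost} $\ell(\al)$ is its length, except that a horizontal segment counts as at most $1$. We lift a path $\al$ to $\tX$ by solving $\dot p=\dot\al V$. This transports cycles, $\ga\mapsto\al_*\ga$.

\begin{lm}\label{lm:transport}
There is $R_1$ with $R_0+4\le R_1\le A^C$ such that the following hold.

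{\rm(a)} All lifts exist. Along a lift of $\al$, the vector $\Im z$ moves by at most $R_1(1+\ell(\al))$, and $z$ moves by at most $R_1(1+\operatorname{length}\al)$.

{\rm(b)} Let $\ga$ be a cycle in $L_\tau\cap Q^R$, and let $\al$ be a loop at $\tau$ of length at most $r/(2R_0)$, where $r\le1/A$. Let $Q'$ contain all critical points in $Q^{R+R_1}$ with values within $r$ of $\tau$. Then $\al_*\ga-\ga$ is homologous in $L_\tau\cap Q^{R+2R_1}$ to a cycle in $(Q')^{3R_1}$.
\end{lm}

\begin{proof}
Consider a path of length at most $r/(2R_0)$ starting at $\tau$. Call a critical point $p'$ active if $|\phi(p')-\tau|\le r$. Outside the balls $|z-z(p')|<R_0$ around the active points we have $\rho\ge r/2$. So a lift travels a total distance at most $1$ outside these balls.

By \eqref{eq:dio}, two active points of one orbit are more than $\chi(2R_0+1)$ apart. Hence a lift visits at most $\chi$ of the balls, and $z$ moves by at most $(\chi+1)(2R_0+1)$. By properness the lift exists. Subdividing an arbitrary path, with $r=1/A$, we get the estimate for $z$. On a horizontal segment, the part where $\Delta<R_0$ consists of at most $\chi$ intervals of total length at most $2\chi R_0$. The rest changes $\Im z$ by at most $2\chi R_0^2$. This proves (a).

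For (b), take a continuous function $\theta:L_\tau\to[0,1]$ equal to $1$ within distance $R_0+2$ of the active points, and to $0$ beyond distance $R_0+3$. Contract $\al$ towards $\tau$ with ratio $t+(1-t)\theta(p)$, and let $F_t(p)$ be the end of the lift of this loop from $p$. The lift exists when $\theta(p)<1$, since it stays away from the balls. Then $F_1$ is the transport along $\al$, and $F_0$ is the identity where $\theta=0$. After a fine subdivision of $\ga$, the cycle $F_0(\ga)-\ga$ is the required one.
\end{proof}

For $\ga\in H_1(L_\tau;\bQ)$ let $I_\ga$ be the germ of $\int_\ga\eta$. Transport of $\ga$ continues it analytically. In particular, $I_\ga$ is holomorphic in any gap containing $\tau$. The proof of (a) also shows that a lift can be stopped only by a critical point which it actually reaches. This gives the following fact.
\begin{equation}\label{eq:ext}
\parbox{0.85\textwidth}{If $\ga$ lies in $Q^R$, it extends to a continuous family of cycles over any disk $D\ni\tau$ of diameter at most $1$ containing no value of a critical point from $Q^{R+2R_1}$. So $I_\ga$ is holomorphic in $D$.}
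\end{equation}

\medskip\noindent
Step 3. Heights of cycles and difference equations.

We use the following result of Binyamini and Vorobjov, and refer to their paper for the notions of *-format and *-degree.

\begin{tm}[{\cite[Theorems 2 and 4]{BV}}]\label{th:BV}
Let a compact set $Z$ and its subsets $Z_1,\dots,Z_r$ be defined by restricted sub-Pfaffian formulas of *-format at most $F$ and *-degree at most $D$. Then $Z$ has a triangulation in which each $Z_i$ is a union of open simplices. The number of simplices and their *-degrees are at most $(D+1)^{C'}$, and their *-formats are at most $C'$. Here $C'$ is computable from $F$, $r$, and the order and degree of the Pfaffian chain.
\end{tm}

Below, $Q$ is a set of at most $\chi$ points and $R$ is moderate. Write $\Im z=\vartheta+\pi\la$ with $|\vartheta_l|\le\pi/2$, and use the chain $e^{\Re z_l}$, $\tan(\vartheta_l/2)$. The set $Q^R$ involves a moderate number of vectors $\la$. So $L_\tau\cap Q^R\cap\{|\Re z|\le\Lambda\}$ has *-format at most $C$ and moderate *-degree. These bounds do not depend on the cutoff $\Lambda$, because rescaling does not change the order or degree of a chain.

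By o-minimality, for large $\Lambda$ this set is a deformation retract of $L_\tau\cap Q^R$. Fix such a $\Lambda$ and a triangulation given by Theorem~\ref{th:BV}, compatibly with the action of $\bZ^k$. A class in $H_1(L_\tau;\bQ)$ has {\it height at most $h$ in $Q^R$}, where $h\ge1$, if it is represented by a simplicial cycle whose coefficients have a common denominator and numerators of size at most $e^h$. Let $b$ be the number of edges, which is moderate. By Cramer's rule,
\begin{equation}\label{eq:rel}
\parbox{0.85\textwidth}{any $b+1$ classes in $H_1(L_\tau;\bQ)$ of height at most $h$ in $Q^R$ satisfy a nontrivial integer relation with coefficients at most $\exp(B^Ch)$.}
\end{equation}

\begin{lm}\label{lm:height}
Let $\ga$ have height at most $h$ in $Q^R$, and let $\al$ have moderate cost and a moderate number of links.

{\rm(a)} The class $\al_*\ga$ has height at most $B^Ch$ in $Q^{R'}$ for any moderate $R'\ge R+R_1(1+\ell(\al))$.

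{\rm(b)} In the situation of Lemma~{\rm\ref{lm:transport}(b)}, with $|Q'|\le\chi$, the class $\al_*\ga-\ga$ has height at most $B^Ch$ in $(Q')^{3R_1}$.

{\rm(c)} $|\int_{\al_*\ga}\eta|\le\mathrm{const}\cdot\exp(B^Cm\operatorname{length}\al)$, with a constant independent of $\al$.
\end{lm}

\begin{proof}
Consider $\{(p,t):\phi(p)=\al(t),\ p\in Q^{R'}\}$ with a large cutoff. In this set $\ga$ is homologous to a simplicial cycle of the last fiber, and every such cycle represents $\al_*\ga$. Triangulate the set compatibly with the vertices and the $1$-skeleta of both end fibers. The unknown cycle and a bounding chain then solve a consistent linear system of moderate size, whose matrix has entries $0,\pm1$. Cramer's rule gives (a). The same argument inside $L_\tau\cap(Q^{R+2R_1}\cup(Q')^{3R_1})$ gives (b).

For (c), repeat the proof of (a) with the cutoff $\Lambda=\mathrm{const}+R_1\operatorname{length}\al$ in the last fiber, which Lemma~\ref{lm:transport}(a) allows. The number of edges, their complexity and their coefficients are bounded independently of $\al$. By Crofton's formula, the projection of each edge to $\bC^2$ has length at most $\mathrm{const}\cdot e^{\Lambda}$. On it $|\eta|\le\mathrm{const}\cdot e^{Cm\Lambda}$.
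\end{proof}

We say that a function $f$, holomorphic in a vertical strip, is {\it of type} $K$ if
\begin{equation}\label{eq:diff}
\sum_{j=0}^dp_jf(\zeta+it_j)=0,\qquad0=t_0<\dots<t_d,\quad p_j\in\bZ\setminus\{0\},
\end{equation}
where $t_d+10$, $1/(t_{j+1}-t_j)$ and $\log|p_j|$ are at most $K$.

\begin{lm}\label{lm:diff}
{\rm(a)} There is one equation \eqref{eq:diff}, with moderate $K$, $t_d\le A_0$ and $t_{j+1}-t_j\ge1/A_0$, which is satisfied by every $I_\ga$ in every gap.

{\rm(b)} Let $\ga$ have height at most $h$ in $Q^R$ and lie over a point of an annulus $r_1<|\tau-s|<r_2$, where $0\le r_1<r_2\le e^{-B}$. Suppose that the annulus contains no value of a critical point from $Q^{R+4R_1}$. Then $I_\ga(s+e^\zeta)$ extends to a function of type $B^Ch$ in the strip $\log r_1<\Re\zeta<\log r_2$.
\end{lm}

\begin{proof}
(a) Choose $q>0$ such that $qa$ is a primitive integer vector, and let $G=\{\la\in\bZ^k:\langle\la,a\rangle=0\}$. For $c\in\bR\setminus\Sigma$ put $X_c=\{\Re\phi=c\}\subset X$. Its preimage $\tX_c$ is $L_c\times\bR$, by vertical transport. The quotient $L_c/G$ is the algebraic curve $\{e^{q\phi}=e^{qc}\}\subset X$. So $H_1(\tX_c;\bQ)$ is finitely generated over $\bQ[G]$, and hence is a torsion module over $\bQ[\bZ^k]$.

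By Theorem~\ref{th:BV}, a compact deformation retract of $X_c$ has a triangulation with at most $n^C$ simplices, compatible with the signs of all $\Re P_l$ and $\Im P_l$. The boundary matrix $\partial_2$ of its preimage has entries $0$ or $\pm$ monomials of degree at most $C$. Take a nonzero minor of maximal size. Since the homology is torsion, this minor annihilates it, by Cramer's rule.

The product of these minors, one for each gap, is a Laurent polynomial of degree at most $n^C$ with integer coefficients at most $\exp(n^C)$. An element $\la\in\bZ^k$ acts on integrals by the shift $\tau\mapsto\tau-2\pi i\langle\la,a\rangle$. Now \eqref{eq:dio} gives (a).

(b) A moderate number of turns around the annulus has length less than $1$. By Lemma~\ref{lm:height}(a) and \eqref{eq:rel}, the classes obtained from $\ga$ by $0,1,\dots,b$ turns satisfy an integer relation with coefficients at most $\exp(B^Ch)$. By \eqref{eq:ext}, the transport of $\ga$ is single-valued on the corresponding part of the strip. The relation extends it, together with $I_\ga$, to the whole strip.
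\end{proof}

We call the strips in both parts of Lemma~\ref{lm:diff} {\it channels}. Their coordinate is $\zeta=\tau$ in (a), and $\zeta=\log(\tau-s)$ in (b).

\begin{lm}\label{lm:hodge}
If a channel contains a closed vertical strip of width $L$, then on this strip $|I_\ga|\le\mathrm{const}\cdot e^{2|\Im\zeta|/L}$.
\end{lm}

\begin{proof}
Outside a finite set of values, the fibers of $e^{q\phi}:X\to\bC^*$ form a smooth family of punctured compact curves. Pull it back to the channel minus a discrete set. It has a vertical period $iT$, and $\ga$ gives a single-valued flat section of its homology. The translates of this section span a finite-dimensional space, on which the period acts by a monodromy operator $M$.

Let $\bar\ga$ be the image of $\ga$ in the homology of the compact curves, and suppose $\bar\ga\ne0$. After scaling, $\bar\ga$ is locally the first element of a symplectic basis, with period matrix $\Omega$. Its Hodge norm satisfies
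$$\|\bar\ga\|^{-2}=\min\{v^*(\Im\Omega)v:\ v_1=1\}.$$
This minimum of harmonic functions is positive and superharmonic, so it extends across the discrete set. Away from a fixed point $\zeta_0$ it dominates a positive multiple of the Green function of the strip with pole $\zeta_0$. That function has order $e^{-\pi|\sigma|/L}$ at $\zeta_0+i\sigma$. Hence $M^j\bar\ga=O(e^{\pi T|j|/2L})$. On classes of loops around the punctures $M$ has finite order. So in all cases $M^j\ga=O(e^{2T|j|/L})$, which proves the lemma.
\end{proof}

\medskip\noindent
Step 4. Solutions of a difference equation in a strip.

Let $f\not\equiv0$ be of type $K$. A {\it window} is a closed interval $J$ of length between $t_d+8$ and $K$. Put
$$\mu(c)=\log\max_{\sigma\in J}|f(c+i\sigma)|.$$
We write $\|f\|_D=\sup_D|f|$, and $D(c,r)$ for the disk of radius $r$ centered at $c$.

\begin{lm}\label{lm:strip}
Let $f$ be of type $K$ in a strip containing $\{c_0\le\Re\zeta\le c_2\}$, and let $N\ge K^C$ with $C$ large enough.

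{\rm(a)} $\log|f(c+i\sigma)|\le\mu(c)+K^C(1+\dist(\sigma,J))$.

{\rm(b)} Suppose that $1/K\le c_1-c_0\le2$, $c_2\ge c_1+2$ and $\mu(c_1)\ge\mu(c_0)+N$. Then
$$\mu(c_2)\ge\mu(c_1)+\tfrac N8(c_2-c_1),\qquad\mu(c)\le\mu(c_2)-\tfrac N{20}\quad\text{for }c_1\le c\le c_2-1.$$
The same holds with left and right interchanged.

{\rm(c)} Let $J\supset[-4,4]$, $L=c_2-c_0$ and $|f|\le\mathrm{const}\cdot e^{2|\Im\zeta|/L}$. Suppose that $\nu(c)=\log\|f\|_{D(c,1/2)}$ is defined on $[c_0,c_2]$, that $\mu\le\nu+N$ there, and that $|\nu(c)-\nu(c')|\le N$ for $|c-c'|\le1$. Then $f$ has at most $K^CN$ zeros with $c_0+4\le\Re\zeta\le c_2-4$ and $|\Im\zeta|\le1/2$.
\end{lm}

\begin{proof}
Part (a) follows by solving \eqref{eq:diff} repeatedly for its first or last term. For the other parts put
$$\Phi(w)=\sum_jp_je^{it_jw},\qquad G_\zeta(w)=\frac1{\Phi(w)}\sum_jp_j\int_\zeta^{\zeta+it_j}e^{w(\zeta+it_j-v)}f(v)\,dv.$$
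By \eqref{eq:diff}, $\partial_\zeta G=wG-f$. Hence
\begin{equation}\label{eq:lap}
\int_{\zeta_0}^{\zeta_2}e^{-wv}f(v)\,dv=e^{-w\zeta_0}G_{\zeta_0}(w)-e^{-w\zeta_2}G_{\zeta_2}(w).
\end{equation}
For a suitable $K'=K^C$ we have $|\Phi(w)|\ge\frac12\max(1,|e^{it_dw}|)$ when $|\Im w|\ge K'$. Apply Jensen's formula and Cartan's minimum modulus estimate \cite[Lecture 11]{Lv} in disks of radius $10K'$ centered on the line $\Im w=K'$. They show that each vertical strip of width $1$ contains at most $K^C$ zeros of $\Phi$, and contains a vertical line on which $|\Phi|\ge\exp(-K^C)$. Call the abscissa of such a line good. On good lines and for $|\Im w|\ge K'$, part (a) gives
$$\log|G_\zeta(w)|\le\mu(\Re\zeta)+K^C\qquad(\Im\zeta\in J).$$
Moreover $G=(f+\partial_\zeta G)/w=O(1/|w|)$ for $|\Im w|\ge K'$.

Let $\zeta_0,\zeta,\zeta_2$ have real parts $c_0<c<c_2$ and the same imaginary part in $J$. Invert the Laplace transform \eqref{eq:lap} along a good line $\Re w=w_0$. By Jordan's lemma we can bend the contours and get
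\begin{equation}\label{eq:inv}
2\pi if(\zeta)=\int_{\Gamma_-}e^{w(\zeta-\zeta_0)}G_{\zeta_0}\,dw-\int_{\Gamma_+}e^{w(\zeta-\zeta_2)}G_{\zeta_2}\,dw,
\end{equation}
where $\Gamma_\pm$ bounds the half-strip $\pm(\Re w-w_0)\ge0$, $|\Im w|\le K'$. If $c$ is at least $1/K$ away from $c_0$ and $c_2$, this yields
\begin{equation}\label{eq:conv}
\mu(c)\le K^C+\max\big(\mu(c_0)+w_0(c-c_0),\ \mu(c_2)-w_0(c_2-c)\big).
\end{equation}

To prove (b), take $c=c_1$ and $w_0\in[N/4,N/4+1]$ in \eqref{eq:conv}. The first entry of the maximum is too small, and the second gives the first inequality. That inequality implies $\mu(c_2)\ge\mu(c_0)+\frac N8(c_2-c_0)$. So for $w_0\in[N/10,N/10+1]$ the second entry is the larger one for all $c$. This gives the second inequality.

To prove (c), move the vertical side of $\Gamma_-$ to a good abscissa in $[-3N,-2N]$, and that of $\Gamma_+$ to one in $[2N,3N]$. By \eqref{eq:lap}, the polar parts of $e^{-w\zeta}G_\zeta$ do not depend on $\zeta$. So the residues add up to one exponential polynomial $Y$. It has at most $K^CN$ exponents $w_j$, counted with multiplicities, and $|\Re w_j|\le3N$. For $|\Im w|>2/L$, equation \eqref{eq:diff} shows that $G_\zeta(w)=\int_\zeta^{\zeta\pm i\infty}e^{w(\zeta-v)}f(v)\,dv$, with the sign for which the integral converges. Thus $G_\zeta$ has no poles there, and $|\Im w_j|\le2/L$.

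Let $\mathcal V(F)$ be the total variation of $\arg F$ along the boundary of $[c_0,c_2]\times[-2,2]$. The complex Rolle theorem \cite{Vo}, \cite{KY} says that $\mathcal V(F)\le\mathcal V(F')+2\pi$. Order the $w_j$ by real parts, and reduce $Y$ to a constant by alternately dividing by an exponential and differentiating. Since $\mathcal V(e^{w\zeta})=2L|\Im w|+8|\Re w|$, we get $\mathcal V(Y)\le K^CN$. So $Y$ vanishes identically or has at most $K^CN$ zeros in this rectangle.

Now let $c_0+4\le c\le c_2-4$. By Jensen's and Cartan's estimates, $f$ has at most $CN$ zeros in $D(c,2)$, and $\log|f|\ge\nu(c)-CN$ on some circle centered at $c$ with radius between $1$ and $2$. On this circle the shifted integrals in \eqref{eq:inv} give
$$\log|f-Y|\le\nu(c)+CN-N\min(c-c_0,\,c_2-c).$$
Unless $c$ is within $C$ of an end, Rouch\'e's theorem shows that $f$ and $Y$ have equally many zeros inside the circle. Summing over points $c$ at unit spacing proves (c).
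\end{proof}

\medskip\noindent
Step 5. Peaks and their improvement.

Put $R_2=R_1(A+4)$. We first collect the critical points whose values nearly collide.

\begin{lm}\label{lm:groups}
There are $\eps\in[1/\Theta,e^{-5B}]$ and a $\bZ^k$-invariant partition of the critical points into groups of at most $\chi$ points with the following properties. The values of each group form a set of diameter at most $\eps$. For every group $Q$, the values of two different groups meeting $Q^{3R_2}$ are at least $e^{3B}\eps$ apart.
\end{lm}

\begin{proof}
Start with singletons and $\eps=e^{-(4\chi+5)B}$. Suppose that after $t$ mergers each group has at most one point in each orbit, and has diameter at most $3(3^t-1)R_2$ in the coordinate $\Im z$. Let $Q'$ and $Q''$ violate the separation. If $Q''$ were the translate of $Q'$ by $\la$, we would have $0<|\la|\le3^{\chi+1}R_2\le e^A$ and $|\langle\la,a\rangle|\le e^{-2B}$, contrary to \eqref{eq:dio}. So $Q'$ and $Q''$ involve disjoint sets of orbits. Merge them, do the same for their translates, and multiply $\eps$ by $e^{4B}$. The assumptions persist, and there can be fewer than $\chi$ mergers.
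\end{proof}

Fix a group $Q$. Let $S$ be the set of values of all groups meeting $Q^{3R_2}$; its cardinality is moderate. We attach the following objects to $Q$.

\smallskip
{\it Holes.} For each of these groups choose a center $s$ within $2\eps$ of all its values, so that the centers have distinct imaginary parts. The holes are the disks $D(s,\eps_1)$, where $\eps_1=e^B\eps$.

{\it Blocks.} Split $\Sigma$ into classes by cutting between consecutive points more than $30$ apart. A block is the closed vertical strip over the $10$-neighborhood of the convex hull of a class.

{\it Squares.} Let $t_j$ be the shifts of Lemma~\ref{lm:diff}(a). Call $\sigma\in\bR$ safe if all numbers $\sigma+t_i-t_j$ are at least $20r_0$ away from $\Im S$. Here $r_0\le1/(1000A_0)$ is a power of $2$ depending only on $B$ and $k$, with $1/r_0$ moderate, and so small that every unit interval contains a safe number. For a square $W$ of side $r$, let $D_W$ be the concentric disk of radius $r$. From now on a square means a maximal closed dyadic square of side at most $r_0$ with $100D_W\cap S=\emptyset$. The squares cover $\bC\setminus S$. If $W$ and $W'$ intersect, their sides differ by a factor at most $2$, so $D_{W'}\subset5D_W$. A {\it core square} is one which lies in a block and meets no hole. In each square we mark a noncritical value, over which we compare classes.

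\begin{defi}{\rm A {\it peak} is a disk $D$ of radius at most $r_0$, together with a function $f\not\equiv0$ holomorphic in $20D$. Its {\it level} is $\log\|f\|_{5D}$, and its {\it index} is $\log(\|f\|_{5D}/\|f\|_D)$. A peak of index at least $N$ is {\it improved} by another peak if the latter has index at least $N/\Theta$ and its level is higher by at least $N/\Theta$.}
\end{defi}

A peak of a class $\ga$ is one with $f=I_\ga$, where $\ga$ lies over a point of $D$. A peak on a square $W$ is one with $D=D_W$. The aim of Steps 5 and 6 is the following statement.

\begin{prop}\label{prop:index}
Let $Q$ be a group, and let $\ga$ have height at most $h$ in $Q^{R_2}$, where $h\ge m$. Then every peak of $\ga$ has index at most $\Theta h$.
\end{prop}

Suppose that $\ga$ has a peak of index $N\ge\Theta h$, with $\Theta$ large enough for the arguments below. We shall transport $\ga$ along paths with a moderate number of links and total cost at most $C\chi(A_0+\chi)\le A$. They are tacitly moved off the critical values not in $S$. The resulting classes have height at most $B^Ch$ in $Q^{2R_2}$. By \eqref{eq:ext}, their integrals are holomorphic in the disks $100D_W$. By Lemma~\ref{lm:diff}, they are of type $K=B^Ch$ in all gaps, and in all annuli of radius at most $e^{-B}$ missing $S$.

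For a pair $(W,f)$ with $f$ holomorphic in $100D_W$, put
$$u(W,f)=\log\|f\|_{D_W},\qquad U(W,f)=\log\|f\|_{5D_W}.$$
A finite family of pairs is {\it linked} if any two members are joined in it by a chain of moderate length, in which consecutive squares intersect and consecutive functions agree.

\begin{lm}\label{lm:three}
Let $M$ be the maximum of $U$ over a linked family. Suppose that for one member $(W,f)$ we have $|f|\le e^{M-N}$ on a disk centered in $W$, of radius at least $1/100$ of its side. Then $u\le M-N/\Theta$ for all members. In particular, a member with $U=M$ is a peak of index at least $N/\Theta$.
\end{lm}

\begin{proof}
By the three circles theorem, each step of a chain divides the lower bound for $M-u$ by at most an absolute constant.
\end{proof}

\begin{lm}\label{lm:move}
A peak can be improved by transport in the following ways.

{\rm(a)} Any peak $(D,f)$ is improved by a peak on a square meeting $6D$.

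{\rm(b)} Suppose that the peak is on a square in a channel, whose center is at $\zeta$-distance at least $9$ from the boundary. Then it is improved by a peak on a square at $\zeta$-distance between $4$ and $7$ from the boundary.

{\rm(c)} Suppose that the peak is on a square meeting $D(s,10\eps_1)$, where $s$ is a center. Then it is improved by a peak on a square outside this disk, reached by a path of length at most $B^C\eps_1$.

Consequently, any peak is improved by a peak on a core square.
\end{lm}

\begin{proof}
(a) Let $D=D(\tau,r)$. If $\tau$ lies in a square of side greater than $r$, increase $r$ to this side. By log-convexity of the maximum modulus, neither the index nor the level decreases. Now all squares meeting $6D$ have side at most $3r$. Choose a circle centered at $\tau$ with radius between $5r$ and $6r$, and a segment joining it to $D(\tau,r/2)$, both at distance at least $r/B^C$ from $S$. The squares meeting them form a linked family. On one of them $u$ is at least the old level, so Lemma~\ref{lm:three} gives an improvement. (If $r$ was increased, $6D$ in the statement refers to the enlarged disk.)

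(b) Let $c_0+i\sigma_0$ be the $\zeta$-coordinate of the center, and take a window $J\ni\sigma_0$. Apply Lemma~\ref{lm:three} to the squares meeting the rectangle $[c_0-1,c_0+1]\times J$ in the channel. We get $\mu\le M-N/\Theta$ on $[c_0-1,c_0+1]$. The value $e^M$ is attained within distance $1$ of the rectangle, at a point with real part $c_1$. By Lemma~\ref{lm:strip}(a), $\mu(c_1)\ge M-K^C$. Hence $1<|c_1-c_0|\le2$; say $c_1>c_0$.

Apply Lemma~\ref{lm:strip}(b). If the channel were unbounded in this direction, $\mu$ would grow with slope at least $N/\Theta$, contrary to Lemma~\ref{lm:height}(c). So we can take $c_2$ at distance $5$ from the boundary. Consider the horizontal segment of length $3/2$ ending at the point where $\mu(c_2)$ is attained. At its left end $u\le\mu(c_2)-N/\Theta$. Lemma~\ref{lm:three}, applied along this segment, gives the required peak, with level at least $\mu(c_2)$.

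(c) Call a square special if, for some distinct $s',s''\in S$, both its side and its distance to $s'$ are within a factor $e^{20}$ of $|s'-s''|$. There are moderately many special squares. If our square is special, apply (a). Otherwise let $s'\in S$ be nearest to it. The square satisfies the assumption of (b) in the largest annulus around $s'$ which contains it, misses $S$, and has outer radius at most $e^{20}\eps_1$. Then (b) leads to a square which is special or lies outside $D(s,10\eps_1)$.

Repeat this as long as the square meets $D(s,10\eps_1)$. If the process does not stop, then after a moderate number of steps it has visited one special square $b+1$ times. The corresponding classes have height at most $B^Ch$ in $Q^{2R_2}$, and their levels increase by at least $N/\Theta$ each time. But in a relation \eqref{eq:rel}, the level of the last class involved exceeds that of the previous ones by at most $B^Ch$. This contradiction proves (c).

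For the last assertion apply (a). Then apply (b) in a gap if the square is not contained in a block, or (c) if it meets a hole.
\end{proof}

\medskip\noindent
Step 6. Passing to a jump.

Repeated transport spreads a cycle over more and more of the leaf. The next lemma brings the radius of its support back to $R_2$.

\begin{lm}\label{lm:jump}
A peak on a core square is improved by a peak of a class which has height at most $B^Ch$ in $(Q')^{R_2}$ for some group $Q'$.
\end{lm}

\begin{proof}
Let the peak be $(W_0,f_0)$. Choose a window $J\supset\Im W_0$ with safe endpoints and length between $A_0+8$ and $A_0+10$. Let $\Pi$ be the rectangle of points $\tau$ of the block of $W_0$ with $\Im\tau\in J$. Its boundary is at least $10r_0$ away from all holes. Choose $\tau_0\in W_0\cap\Pi$ with $\dist(\Re\tau_0,\Sigma)>4\eps$. This is possible because the side of $W_0$ is at least $\eps_1/1000$.

From each center in $\Pi$ draw a horizontal cut directed away from the line $\Re\tau=\Re\tau_0$. Let $\pr$ be the map which pushes each punctured hole radially onto its boundary and is the identity elsewhere. Join $\tau_0$ to $\tau\in\Pi$ by a vertical and then a horizontal segment. Let $y_\tau$ be the germ at $\pr(\tau)$ obtained by continuing $f_0$ along the image of this path under $\pr$. At a point of a cut there are two limit germs $y_\tau^\pm$.

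The pairs $(W,y_\tau)$ with $\pr(\tau)\in W$ form a linked family, because the number of squares meeting $\pr(\Pi)$ is moderate. Let $M$ be the maximum of $U$ over it. It is at least the level of our peak, and Lemma~\ref{lm:three} gives
\begin{equation}\label{eq:low}
u\le M-N_1\quad\text{on the whole family},\qquad N_1=N/\Theta.
\end{equation}

Take a class of height at most $B^Ch$ in $Q^{2R_2}$, and a loop of length at most $B^C\eps_1$, with moderately many links, which touches the hole of a group $Q'$. Apply Lemma~\ref{lm:transport}(b) with $r=e^{2B}\eps$. By Lemmas~\ref{lm:groups} and \ref{lm:height}, the variation of the class along the loop has height at most $B^Ch$ in $(Q')^{3R_1}$. After transport of cost at most $A$ it has height at most $B^Ch$ in $(Q')^{R_2}$. Call the integrals of such classes {\it jumps}. In particular, $y_\tau^+-y_\tau^-$ is a jump: it is the variation around the boundary of a hole, transported along the cut. We have to improve our peak by a peak of a jump.

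\smallskip
{\it Claim.} There is $N_2=N_1/\Theta$ with the following property. Let $\al\subset\Pi$ consist of at most three segments and lead from $\tau_1$ to $\tau_2$. Suppose that the continuation of $y_{\tau_1}$ along $\pr(\al)$ has $u\ge M-N_2$ on a square containing $\pr(\tau_2)$. Then the lemma holds.

\smallskip
Indeed, we may assume that $\al$ avoids the centers and is transversal to the cuts. The continuation equals $y_{\tau_2}$ plus moderately many terms $\pm(y_\tau^+-y^-_\tau)$, one for each crossing $\tau$ of a cut, continued along the rest of $\pr(\al)$. By \eqref{eq:low}, one such jump has $u\ge M-2N_2$ at the end of the path. At its crossing it has $u\le M-N_1+1$, again by \eqref{eq:low}. Lemma~\ref{lm:three}, applied along $\pr(\al)$, gives a peak of this jump with index at least $N_1/\Theta'$ and level at least $M-2N_2+N_1/\Theta'$. Here $\Theta'=\exp(B^C)$ does not depend on $N_2\le N_1/10$. The choice $N_2=N_1/(10\Theta')$ proves the Claim.

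\smallskip
Now let $(W,f)$, with $f=y_{\tau_1}$, be a member with $U=M$. Let $\tau_*$ be a point of the closure of $5D_W$ where $|f|=e^M$. There are four cases.

\smallskip
{\it Case 1: $W$ meets $D(s,2\eps_1)$ for a center $s$.} By \eqref{eq:low}, $(W,f)$ has index at least $N_1$. Lemma~\ref{lm:move}(c) improves it to $(W',f')$, where $5D_{W'}$ lies in $\Pi$ and misses the holes. Let $f''$ be the continuation of $f$ along the image under $\pr$ of a segment from $\tau_1$ to $W'$. If $|f''|\ge e^M$ somewhere in $5D_{W'}$, the Claim applies. Otherwise $f'-f''$ has on $W'$ a peak of index at least $N_1/\Theta$ and level at least $M+N_1/\Theta$. It is a jump, so we are done.

In the remaining cases $W$ meets no disk $D(s,2\eps_1)$. Then $\tau_1\in W$, and $5D_W$ misses the holes.

\smallskip
{\it Case 2: $\tau_*\in\Pi$.} Apply the Claim to the segment $[\tau_1,\tau_*]$.

\smallskip
{\it Case 3: $\tau_*$ lies in the block, above or below $\Pi$.} Say it lies above. The equation of Lemma~\ref{lm:diff}(a) holds for $f_0$ on the line $\Re\tau=\Re\tau_0$. By the choice of $\tau_0$, the map $\pr$ does not move this line across $S$. Continue all terms of the equation horizontally. Since the upper end of $J$ is safe, we obtain an expression of $f(\tau_*)$ through the values of the germs $y_\tau$ at the points $\tau=\tau_*-i(t_d-t_j)$, $j<d$. These points lie in $\Pi$, outside the holes. So \eqref{eq:low} gives $M\le M-N_1+B^C$, and this case is impossible.

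\smallskip
{\it Case 4: $\tau_*$ lies outside the block.} Say it lies to the right of the right side $\Re\tau=c_0$ of $\Pi$. Then $f$ is holomorphic in a gap of width greater than $30$. If $f$ has $u\ge M-N_2$ on a square meeting that side, apply the Claim to a path which goes from $\tau_1$ to the side and then along it.

Otherwise the function $\mu$ of $f$ is at most $M-N_2$ for $|c-c_0|\le r_0/4$. On the other hand $\mu(\Re\tau_*)\ge M-K^C$ by Lemma~\ref{lm:strip}(a). So Lemma~\ref{lm:strip}(b) applies with $c_1=\Re\tau_*$. As in the proof of Lemma~\ref{lm:move}(b), the gap is bounded on the right, and we get an improved peak of $f$ on a core square of the next block. This square lies in the same gap, and contains a point with imaginary part in $J$.

Start again from this peak, with the same window. Near the left side of the new rectangle all germs $y_\tau$ coincide with $f$. There $\log|f|$ is below the new level, by Lemma~\ref{lm:strip}(a) and the second inequality of Lemma~\ref{lm:strip}(b). Thus Case 4 can recur only towards the right, and so at most $\chi$ times. After that we finish by the Claim or by Case 1.
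\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:index}]
Apply Lemmas~\ref{lm:move} and \ref{lm:jump} alternately. After each round, translate the new group by an element of $\bZ^k$ to one of at most $\chi$ fixed representatives. This preserves heights, levels and indices. In round $t$, Lemma~\ref{lm:move} gives a peak on a core square for a class of height at most $B^{Ct}h$ in $Q^{2R_2}$. Its index, and its gain in level over the previous round, are at least $N/\Theta^t$.

A nonzero class in $Q^{2R_2}$ lies over a point whose imaginary part is within $2R_2$ of $\Im\phi(Q)$. So only moderately many pairs of a representative and a core square can occur. After a moderate number of rounds one pair has occurred $b+1$ times. For $N\ge\Theta h$, with $\Theta$ large enough, all these rounds can be carried out, and the gains contradict \eqref{eq:rel} as in Lemma~\ref{lm:move}(c).
\end{proof}

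\medskip\noindent
Step 7. Counting the zeros.

\begin{proof}[Proof of Theorem~\ref{th:gen}]
Lift the ovals $O_\tau$ to $\{\Im z=0\}$, and take a group $Q$ containing a point with all $|\Im z_l|\le\pi$. Each oval is a connected component of a Pfaffian set of moderate degree. As in Lemma~\ref{lm:height}, it has moderate height in $Q^{R_1}$. Hence Proposition~\ref{prop:index} bounds by $N=\Theta m$ the indices of all peaks of $I$ centered on $J_0$. The same bound holds for its continuations along paths of cost at most $A$ with moderately many links.

Put $d(\tau)=\dist(\tau,\Sigma)$. We claim that $I$ has at most $\Theta m$ zeros in
$$\mathcal U=\{\tau+i\sigma:\ \tau\in J_0,\ |\sigma|<\min(r_0,d(\tau))/100\}.$$
We have two estimates at our disposal. First, by Jensen's formula, $I$ has at most $CN$ zeros in each disk $D(\tau,\min(r_0,d(\tau)/20))$ with $\tau\in J_0$. Second, in a channel the values of $u$ on intersecting squares differ by at most $N$. Together with Lemma~\ref{lm:hodge}, this verifies the assumptions of Lemma~\ref{lm:strip}(c), with moderate $K$ and with $B^CN$ in place of $N$, whenever $c_0$ and $c_2$ are at least $5$ away from the boundary.

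The part of $\mathcal U$ where $d\ge10$ is handled by Lemma~\ref{lm:strip}(c) in the gaps. The part where $e^{-2B}\le d\le10$ is covered by moderately many of the disks. Finally, for $c\in\Sigma$, cut the punctured disk $0<|\tau-c|<e^{-B}$ into annuli by the circles centered at $c$ through the points of $S$. The points with $d(\tau)=|\tau-c|$ within a factor $e^{10}$ of one of the bounding radii are again covered by moderately many disks. To the other points we apply Lemma~\ref{lm:strip}(c) with $\zeta=\log(\pm(\tau-c))$. This proves the claim.

It remains to undo the perturbation of Step 1. Let the original integral have zeros $\tau_j$ of multiplicities $m_j$ inside $J_0$. Choose $0<r<r_0$ so that they are at least $3r$ apart from each other and from the ends of $J_0$. A sufficiently small disk centered at $\tau_j$ is a peak of index greater than $m_j$. Take the perturbation so small that this remains true, and that $m_j$ complex zeros remain within $r/1000$ of $\tau_j$. Then $m_j\le N$ for all $j$. At most $\chi$ of the points $\tau_j$ are within $r$ of $\Sigma$. The zeros coming from all the others lie in $\mathcal U$. Hence
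$$\sum_jm_j\le\chi N+\Theta m\le m\exp(B^C),$$
which is the required bound.
\end{proof}

\begin{thebibliography}{BMN2}

\bibitem[Ar]{Ar} V.~I.~Arnold, \emph{Arnold's problems}, Springer, Berlin, 2004.

\bibitem[BD]{BD} G.~Binyamini, G.~Dor, A uniform version of the Petrov--Khovanskii theorem, arXiv:1108.1846.

\bibitem[BNY]{BNY} G.~Binyamini, D.~Novikov, S.~Yakovenko, On the number of zeros of Abelian integrals, Invent. Math. 181 (2010), 227--289.

\bibitem[BV]{BV} G.~Binyamini, N.~Vorobjov, Effective cylindrical cell decompositions for restricted sub-Pfaffian sets, Int. Math. Res. Not. (2022); arXiv:2004.06411.

\bibitem[BM]{BM} M.~Bobie\'nski, P.~Marde\v si\'c, Pseudo-Abelian integrals along Darboux cycles, Proc. Lond. Math. Soc. 97 (2008), 669--688.

\bibitem[BMN1]{BMN1} M.~Bobie\'nski, P.~Marde\v si\'c, D.~Novikov, Pseudo-Abelian integrals: unfolding generic exponential case, arXiv:0903.2673.

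\bibitem[BMN2]{BMN2} M.~Bobie\'nski, P.~Marde\v si\'c, D.~Novikov, Pseudo-Abelian integrals on slow-fast Darboux systems, arXiv:1007.2001.

\bibitem[Br]{Br} A.~Braghtha, On the number of isolated zeros of pseudo-Abelian integrals: degeneracies of the cuspidal type, arXiv:1506.05964.

\bibitem[DLS]{DLS} G.~Dong, C.~Liu, Y.~Sun, A polynomial bound for the zeros of Abelian integrals, arXiv:2612.22725.

\bibitem[Fo]{Fo} G.~Forni, Deviation of ergodic averages for area-preserving flows on surfaces of higher genus, Ann. of Math. 155 (2002), 1--103.

\bibitem[GI]{GI} A.~Glutsyuk, Yu.~Ilyashenko, Restricted version of the infinitesimal Hilbert 16th problem, Mosc. Math. J. 7 (2007), 281--325.

\bibitem[IY]{IY} Yu.~Ilyashenko, S.~Yakovenko, Double exponential estimate for the number of zeros of complete Abelian integrals and rational envelopes of linear ordinary differential equations with an irreducible monodromy group, Invent. Math. 121 (1995), 613--650.

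\bibitem[Kh]{Kh} A.~Khovanskii, Real analytic manifolds with the property of finiteness, and complex Abelian integrals, Funct. Anal. Appl. 18 (1984), 119--127.

\bibitem[KY]{KY} A.~Khovanskii, S.~Yakovenko, Generalized Rolle theorem in $\bR^n$ and $\bC$, J. Dynam. Control Systems 2 (1996), 103--123.

\bibitem[Le]{Le} A.~F.~Leont'ev, \emph{Exponential series} (Russian), Nauka, Moscow, 1976.

\bibitem[Lv]{Lv} B.~Ya.~Levin, \emph{Lectures on entire functions}, Amer. Math. Soc., Providence, 1996.

\bibitem[No]{No} D.~Novikov, On limit cycles appearing by polynomial perturbation of Darbouxian integrable systems, Geom. Funct. Anal. 18 (2009); arXiv:0704.3217.

\bibitem[NS]{NS} D.~Novikov, B.~Shapiro, On global non-oscillation of linear ordinary differential equations with polynomial coefficients, arXiv preprint, March 2015.

\bibitem[OA]{OA} OpenAI, Uniform bounds for planar polynomial limit cycles, preprint, September 2026, github.com/openai/math.

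\bibitem[Va]{Va} A.~Varchenko, Estimate of the number of zeros of an Abelian integral depending on a parameter and limit cycles, Funct. Anal. Appl. 18 (1984), 98--108.

\bibitem[Vo]{Vo} M.~Voorhoeve, On the oscillation of exponential polynomials, Math. Z. 151 (1976), 277--294.

\end{thebibliography}

\end{document}
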